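\documentclass[12pt,a4paper,reqno,oneside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Kc}{\mathcal{K}}
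\newcommand{\Ec}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[A sharp Zvonkin--Veretennikov theorem in infinite dimensions]{A Sharp Zvonkin--Veretennikov Theorem\\ in Infinite Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.} We study stochastic differential equations in a Hilbert space driven by a weighted cylindrical fractional Brownian motion $\sqrt{Q}B^H$ with arbitrary Hurst parameters $H_k\in(0,\frac12]$. We prove that there is a unique strong solution, which is Malliavin differentiable, whenever the drift $b$ is measurable and $Q^{-1/2}b$ is bounded. This removes the smallness, summability and integrability assumptions from a theorem of Ba\~nos, Bauer, Meyer-Brandis and Proske, and we show that the remaining condition on the range of $b$ is optimal. The well-posedness result also allows a diagonal dissipative linear term. In particular, the strong uniqueness theorem of Da Prato, Flandoli, Priola and R\"ockner for bounded measurable drifts holds for every initial condition. The proof rests on a dimension-free Hilbert--Schmidt estimate for the linearized equation.

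\medskip
\noindent\textbf{Keywords.} Regularization by noise; fractional Brownian motion; strong solutions of SDEs; measurable drift; Malliavin calculus

\section{Introduction}

This paper is about strong solutions of infinite-dimensional stochastic differential equations (SDEs) whose drift is only measurable. Our aim is to find the exact condition on the range of the drift under which an additive noise guarantees well-posedness.

Let $\Hc$ be a separable Hilbert space and $b:[0,1]\times\Hc\to\Hc$ a bounded Borel function. The ordinary differential equation $\frac{d}{dt}X_t=b(t,X_t)$ may have many solutions or none. For $\Hc=\R^d$, A.~K.~Zvonkin \cite{Zvonkin} and A.~Y.~Veretennikov \cite{Ver} discovered that adding a Brownian motion produces a unique strong solution, and A.~M.~Davie \cite{Davie} strengthened this to path-by-path uniqueness. A fractional Brownian motion with Hurst parameter $H<\frac12$ also restores well-posedness, see \cite{NO,CG,Le,GG}. For $H>\frac12$ it does not: E.~Hess-Childs and K.~Rowan \cite{HR} constructed bounded drifts on $\R^2$ for which pathwise uniqueness fails.

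In infinite dimensions, most of the literature concerns the equation
\begin{equation}\label{eq:DFPR}
dX_t=(AX_t+b(X_t))\,dt+dW_t,\qquad X_0=x\in\Hc,
\end{equation}
where $W$ is a cylindrical Brownian motion and $A$ is self-adjoint and negative definite. If $(-A)^{-1+\delta}$ is of trace class for some $\delta\in(0,1)$, G.~Da Prato, F.~Flandoli, E.~Priola and M.~R\"ockner \cite{DFPR} proved pathwise uniqueness for bounded measurable $b$ and \emph{almost every} $x$ with respect to the Gaussian invariant measure of the linear equation. See \cite{DFPR15,DFRV} for unbounded drifts. The results that cover \emph{every} $x$ require some continuity of $b$. H\"older drifts are treated by Da Prato and Flandoli \cite{DF} and by L.~Anzeletti, O.~Butkovsky, M.~Gerencs\'er and A.~Shaposhnikov \cite{ABGS}, and Dini drifts by F.-Y.~Wang \cite{Wang} and by S.~Lu, X.~Yang and Y.~Li \cite{LYL}. Priola \cite{Priola} lists pathwise uniqueness for every $x$ as open even for bounded continuous $b$. For drifts whose components decay very fast, see also L.~Wresch \cite{Wresch}.

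The work closest to ours is that of D.~Ba\~nos, M.~Bauer, T.~Meyer-Brandis and F.~Proske \cite{BBMP}, see also \cite{BM}. They dispense with the operator $A$ and consider
\begin{equation}\label{eq:A0}
X_t=x+\int_0^t b(s,X_s)\,ds+\Bb_t,\qquad \Bb_t=\sum_{k\ge1}\lambda_kB^{H_k}_te_k,
\end{equation}
where $\{e_k\}$ is an orthonormal basis and the $B^{H_k}$ are independent fractional Brownian motions. Their main theorem gives a unique Malliavin differentiable strong solution provided that
\[
\sum_kH_k<\frac16,\qquad \sup_kH_k<\frac1{12},\qquad \sum_k\frac{\lambda_k}{\sqrt{H_k}}<\infty,\qquad \sum_k\frac{\|b_k\|_\infty}{\lambda_k}<\infty,
\]
where $b_k=\langle b,e_k\rangle$, and provided that the rescaled restrictions of the $b_k$ to $\R^d$ satisfy summable $L^1$-bounds uniformly in $d$.

We prove the same conclusion for \emph{all} $H_k\in(0,\frac12]$ and \emph{all} positive weights $\lambda\in\ell^2$, under the single assumption
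\begin{equation}\label{eq:cond}
\sup_{t,z}\|b(t,z)\|_Q<\infty,\qquad\text{where}\quad \|h\|_Q^2:=\sum_{k\ge1}\frac{\langle h,e_k\rangle^2}{\lambda_k^2}.
\end{equation}
Here $Qe_k=\lambda_k^2e_k$, so that $\|h\|_Q<\infty$ means $h\in Q^{1/2}\Hc$. This is Theorem~\ref{thm:main}, which also gives Lipschitz dependence on $x$ and $b$. The theorem allows an additional term $AX_t\,dt$ with $Ae_k=-a_ke_k$ and $a_k\ge0$. Taking $H_k=\frac12$ and $\lambda_k=1$, we obtain strong well-posedness of \eqref{eq:DFPR} for every bounded measurable $b$ and every $x$ (Corollary~\ref{cor:DFPR}).

For equation \eqref{eq:A0} the result is optimal. Let $\Kc\subset\Hc$ be bounded, closed and convex with $0\in\Kc$. Theorem~\ref{thm:sharp} states that \eqref{eq:A0} is well-posed for all Borel drifts with values in $\Kc$ if and only if $\Kc\subset Q^{1/2}\Hc$. Otherwise both weak existence and uniqueness in law fail for some such drifts. By \cite{HR}, the range $H_k\le\frac12$ cannot be extended to a larger interval either. We do not claim optimality for unbounded $A$, where regular drifts outside \eqref{eq:cond} can be treated \cite{ABGS,LYL}, and we do not address path-by-path uniqueness.

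Let us describe the method. We divide the $k$-th coordinate by $\lambda_k$ and approximate the resulting drift by smooth finite-dimensional functions $f$. For a solution $Y$ put $G_r=\nabla f(r,Y_r)$. The central result, Proposition~\ref{prop:linear}, bounds the fundamental matrix of the linearized equation in terms of $\|f\|_\infty$ alone, independently of the dimension and of the sequences $H$ and $a$. The rest follows the scheme
\[
\fbox{Linearized estimate}+\fbox{Occupation estimate}\Rightarrow\fbox{Strong well-posedness}
\]
and requires neither compactness nor the Yamada--Watanabe principle.

The linearized estimate has to overcome one obstacle at each end of the range of Hurst parameters. For $H_k=\frac12$ bounded drifts are critical. The pointwise bound on the correlation of $G_r$ and $G_{r+\delta}$ is then of order $\delta^{-1}$, which is not integrable. We replace it by a square function whose integral in $\delta$ telescopes. For $H_k\to0$ the law of the solution can be singular with respect to that of the noise (Remark~\ref{rem:singular}), so Girsanov's theorem cannot remove the drift. We use it only in the coordinates with $H_k\ge\frac14$, and treat the drift in the other coordinates as a perturbation. This controls the first two iterated integrals of $G$, and an induction over time scales then controls the whole linear equation.

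Several ingredients are adapted from earlier work. The bound on the first iterated integral is a dimension-free relative of Davie's estimate \cite{Davie}. The dyadic martingale decomposition comes from K.~L\^e's stochastic sewing lemma \cite{Le,LeBanach}, and the increments twisted by a semigroup from M.~Gubinelli and S.~Tindel \cite{GT}. Conditional norms and the John--Nirenberg inequality are used in this context in \cite{GG,LeJN}. Dimension-free Gaussian smoothing is basic in \cite{ABGS}. A martingale energy bound related to our Lemma~\ref{lem:square} is used for uniqueness in law in \cite[Lemma 2.3]{LYL}. No result of \cite{BBMP} is needed in our proofs.

Section~\ref{sec:prelim} collects facts on Gaussian smoothing and fractional Brownian motion. Section~\ref{sec:weak} introduces the noise and proves the occupation estimate. Section~\ref{sec:strong} contains the main theorem, and Section~\ref{sec:examples} gives examples and the proof of optimality. The estimate of the iterated integrals and two martingale inequalities are in the appendices.

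\subsection*{Notation}
We work on $[0,1]$. Any other finite horizon reduces to this one by scaling.
\begin{itemize}
\item $|\cdot|$ is the norm of $\R^d$ or $\ell^2$, and $\|\cdot\|$ is the Hilbert--Schmidt norm. We identify $\R^d$ with the first $d$ coordinates of $\R^\N$ and write $\pi_d$ for the projection onto them.
\item Sequences such as $\omega(\tau)=\{\omega_k(\tau)\}_k$ are identified with diagonal matrices.
\item $\nabla$ is the spatial Jacobian, $\partial_h$ is the derivative in direction $h$, and $f_r:=f(r,\cdot)$.
\item $\E_s:=\E[\,\cdot\,|\Fc_s]$ and $\|F\|_{p|s}:=\operatorname{ess\,sup}\,(\E_s\|F\|^p)^{1/p}$.
\item $C$ denotes a constant that depends only on a bound $M$ for the drift and on a moment exponent $p\ge2$. Constants $C_f$ may also depend on a smooth function $f$ and on the dimension.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Gaussian smoothing}
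For a nonnegative diagonal matrix $\Lambda$ put $P_\Lambda g(z):=\E g(z+\Lambda^{1/2}\zeta)$, where $\zeta$ is standard normal in $\R^d$.

\begin{lemma}\label{lem:smooth}
Let $\Lambda$ be invertible and let $g:\R^d\to\R^m$ be measurable with $|g|\le M$. Then for $h\in\R^d$
\[
\|(\nabla P_\Lambda g)\Lambda^{1/2}\|\le M,\quad |\partial_hP_\Lambda g|\le M|\Lambda^{-1/2}h|,\quad \|(\nabla\partial_hP_\Lambda g)\Lambda^{1/2}\|\le2M|\Lambda^{-1/2}h|.
\]
\end{lemma}
\begin{proof}
We have $\Lambda_k^{1/2}\partial_kP_\Lambda g(z)=\E[g(z+\Lambda^{1/2}\zeta)\zeta_k]$. Bessel's inequality gives the first bound, which implies the second. For the third, apply the first bound with $\Lambda/2$ to the function $\partial_hP_{\Lambda/2}g$.
\end{proof}

Let $(\xi,\xi')$ be a centered Gaussian vector in $\R^d\times\R^d$ whose covariance dominates $\Lambda\oplus\Lambda'$. It has the law of $(\eta+\Lambda^{1/2}\zeta,\eta'+\Lambda'^{1/2}\zeta')$, where $(\eta,\eta')$ is centered Gaussian and $(\eta,\eta')$, $\zeta$, $\zeta'$ are independent. Hence, for bilinear $\beta$ and bounded measurable $F,F'$,
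\begin{equation}\label{eq:decouple}
\E\beta\big(F'(\xi'),F(\xi)\big)=\E\beta\big(P_{\Lambda'}F'(\eta'),P_\Lambda F(\eta)\big).
\end{equation}

\subsection{Fractional Brownian motion}
Let $W$ be a Brownian motion with respect to a filtration $\Fb$, and let $H\in(0,\frac12]$. By \cite[Proposition 5.1.3]{Nualart}, $B_t^H=\int_0^tK_H(t,s)\,dW_s$ is a fractional Brownian motion, so that $\E|B^H_t-B^H_s|^2=|t-s|^{2H}$. Here
\begin{gather*}
K_H(t,s)=c_H\Big[\Big(\frac st\Big)^{\frac12-H}(t-s)^{H-\frac12}+\Big(\frac12-H\Big)s^{\frac12-H}\int_s^tu^{H-\frac32}(u-s)^{H-\frac12}du\Big],\\
c_H^2=\frac{2H\,\Gamma(\frac32-H)}{\Gamma(H+\frac12)\Gamma(2-2H)}\in\Big[\frac H2,3H\Big].
\end{gather*}
Note that $K_{1/2}=1$. We need local non-determinism with a constant independent of $H$.

\begin{lemma}\label{lem:LND}
For $0\le u<r\le1$ we have $\Var(B^H_r|\Fc_u)\ge\frac1{16}(r-u)^{2H}$.
\end{lemma}
\begin{proof}
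For $w\ge(u+r)/2$ we have $K_H(r,w)^2\ge\frac12c_H^2(r-w)^{2H-1}$. Therefore $\int_u^rK_H(r,w)^2dw\ge\frac{c_H^2}{4H}(\frac{r-u}2)^{2H}$.
\end{proof}

For bounded measurable $\phi$, the equation $\int_0^tK_H(t,s)v_s\,ds=\int_0^t\phi_s\,ds$, $t\in[0,1]$, is solved by $v=\phi$ if $H=\frac12$, and otherwise by
\begin{equation}\label{eq:inverse}
v_s=\frac{s^{H-\frac12}}{c_H\Gamma(H+\frac12)\Gamma(\frac12-H)}\int_0^s(s-u)^{-\frac12-H}u^{\frac12-H}\phi_u\,du.
\end{equation}
See \cite[Theorem 2.1]{DU} and \cite{NO}. The factor $c_H\Gamma(H+\frac12)$ accounts for the normalization of the kernel. Since $u\le s$ in \eqref{eq:inverse}, Young's inequality gives
\begin{equation}\label{eq:cost}
\int_0^1v_s^2\,ds\le\frac CH\int_0^1\phi_s^2\,ds.
\end{equation}

We use Girsanov's theorem in the following form. Let $W=\{W^k\}_k$ be a cylindrical $\Fb$-Brownian motion and $v$ a progressive $\ell^2$-valued process with $\int_0^1|v_s|^2ds\le\kappa$ for a constant $\kappa$. Then $\widetilde W=W+\int_0^\cdot v_s\,ds$ is a cylindrical $\Fb$-Brownian motion under $d\widetilde\Pb=\exp(-\int_0^1\langle v,dW\rangle-\frac12\int_0^1|v|^2ds)\,d\Pb$. By the Cauchy--Schwarz inequality,
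\begin{equation}\label{eq:girsanov}
\E_sF\le e^{\kappa/2}(\widetilde\E_sF^2)^{1/2}\quad\text{and}\quad \E F\le e^{\kappa/2}(\widetilde\E F^2)^{1/2}\qquad\text{for }F\ge0.
\end{equation}

\section{Cylindrical fractional Brownian motion and weak solutions}\label{sec:weak}

From now on we fix sequences $H_k\in(0,\frac12]$, $a_k\ge0$ and $\lambda_k>0$ with
\begin{equation}\label{eq:standing}
\sup_k\lambda_k<\infty,\qquad\sum_k\lambda_k^2(1\vee a_k)^{-2H_k}<\infty.
\end{equation}
We put $Ae_k=-a_ke_k$ and $S_t:=\{e^{-a_kt}\}_k$. For $A=0$, condition \eqref{eq:standing} just says that $\lambda\in\ell^2$.

A \emph{stochastic basis} is a filtered probability space $(\Omega,\Fc,\Fb,\Pb)$ satisfying the usual conditions, together with a cylindrical $\Fb$-Brownian motion $W=\{W^k\}_k$. Let $B^{H_k}$ be constructed from $W^k$, and define
\[
Z^k_t:=\int_0^te^{-a_k(t-s)}dB_s^{H_k}:=B_t^{H_k}-a_k\int_0^te^{-a_k(t-s)}B^{H_k}_s\,ds.
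\]
By the stochastic Fubini theorem, $Z^k_t=\int_0^tL_k(t,w)\,dW^k_w$ for a deterministic kernel $L_k$. We set
\begin{gather*}
\Sigma_k(u,r):=\Var(Z_r^k|\Fc_u)=\int_u^rL_k(r,w)^2dw,\\
\omega_k(\tau):=(\tau\wedge a_k^{-1})^{2H_k},\qquad \Theta_k(\tau):=\big(e^{-2a_k\tau}+\omega_k(1)\big)^{1/2}.
\end{gather*}
The function $\Theta$ is nonincreasing. It is chosen to dominate both the semigroup and the standard deviation of $Z$. We call a vector $h$ \emph{rough} if $h_k=0$ whenever $H_k\ge\frac14$.

\begin{lemma}\label{lem:variance}
Let $c_0=2^{-9}$, $0\le u<r\le1$ and $\tau=r-u$. Then
\begin{gather}
c_0\,\omega(\tau)\le\Sigma(u,r)\le\omega(\tau),\label{eq:var}\\
\tau\,\Theta(\tau)^2\le\int_0^\tau\Theta(\theta)^2d\theta\le2\omega(\tau),\label{eq:theta}\\
|\omega(\tau)^{-1/2}S_\tau h|\le\begin{cases}\tau^{-1/2}|h|&\text{for all }h\in\ell^2,\\ \tau^{-1/4}|h|&\text{for rough }h.\end{cases}\label{eq:shift}
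\end{gather}
\end{lemma}
\begin{proof}
We drop the index $k$. The variable $\chi:=Z_r-e^{-a\tau}Z_u$ has conditional variance $\Sigma(u,r)$, and
\[
\chi=B^H_r-B^H_u-a\int_u^re^{-a(r-s)}(B^H_s-B^H_u)\,ds.
\]
For $a>0$ this equals $\int_0^\infty ae^{-a\theta}(B^H_r-B^H_{r-(\theta\wedge\tau)})\,d\theta$. The inequalities of Minkowski and Jensen give $\|\chi\|_{L^2}\le(\tau\wedge a^{-1})^H$, which is also true for $a=0$. This is the upper bound in \eqref{eq:var}. If $a\tau\le\frac18$, the displayed formula and Lemma~\ref{lem:LND} give $\Sigma(u,r)^{1/2}\ge(\frac14-a\tau)\tau^H\ge\frac18\tau^H$. In general we use that $\Sigma(u,r)$ is nonincreasing in $u$ and replace $\tau$ by $\tau\wedge(8a)^{-1}$. This proves \eqref{eq:var}.

Since $\tau\le1$ and $2H\le1$, we have $\int_0^\tau e^{-2a\theta}d\theta\le\tau\wedge a^{-1}\le\omega(\tau)$ and $\tau\omega(1)\le\tau^{2H}\omega(1)\le\omega(\tau)$. This gives \eqref{eq:theta}. Finally, $\tau^{-2H}\omega(\tau)\ge1\wedge(a\tau)^{-1}\ge e^{-2a\tau}$, which gives \eqref{eq:shift}.
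\end{proof}

By \eqref{eq:standing} and \eqref{eq:var}, the series $\Zb_t:=\sum_k\lambda_kZ_t^ke_k$ converges in $\Hc$, almost surely and in $L^2$, for each $t$. If $A=0$, then $\Zb=\Bb$. The equation we study is
\begin{equation}\label{eq:SDE}
X_t=e^{tA}x+\int_0^te^{(t-s)A}b(s,X_s)\,ds+\Zb_t,\qquad t\in[0,1].
\end{equation}

\begin{definition}
A \emph{weak solution} is a stochastic basis together with a progressive $\Hc$-valued process $X$ such that \eqref{eq:SDE} holds almost surely for each $t$. It is \emph{strong} if $X$ is adapted to the augmented filtration of $\{B^{H_k}\}_k$. \emph{Pathwise uniqueness} holds if any two solutions on the same basis are modifications of each other. \emph{Uniqueness in law} holds if all solutions have the same finite-dimensional distributions.
\end{definition}

The process $X-\Zb$ always has a continuous modification. So whenever $\Zb$ is continuous, solutions can be taken continuous, and pathwise uniqueness means indistinguishability.

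It is convenient to normalize the coordinates. The map $\iota z:=\{\langle z,e_k\rangle/\lambda_k\}_k$ is a Borel isomorphism of $\Hc$ onto a Borel subset of $\R^\N$ that contains $\ell^2$. Put $y=\iota x$ and $f(t,\iota z)=\iota b(t,z)$, and let $f=0$ outside $[0,1]\times\iota\Hc$. If $\|b\|_Q\le M$, then $f:[0,1]\times\R^\N\to\ell^2$ is Borel with $|f|\le M$. Up to modifications, \eqref{eq:SDE} is equivalent to the equation
\begin{equation}\label{eq:Y}
Y_t=S_ty+\int_0^tS_{t-s}f(s,Y_s)\,ds+Z_t
\end{equation}
for the process $Y=\iota X$, whose coordinates we take continuous.

\begin{definition}
An \emph{$M$-perturbation} starting at $y$ is a process
\[
U_t=S_ty+\int_0^tS_{t-s}\phi_s\,ds+Z_t,
\]
where the \emph{drift} $\phi$ is a progressive $\ell^2$-valued process with $|\phi|\le M$.
\end{definition}

The following occupation estimate applies in particular to weak solutions.

\begin{proposition}\label{prop:occupation}
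Let $U$ be an $M$-perturbation starting at $y$. For every $r\in(0,1]$ and every Borel function $g\ge0$ on $\R^\N$,
\[
\E g(U_r)\le C\big(\E g(S_ry+Z_r)^2\big)^{1/2}.
\]
\end{proposition}
\begin{proof}
We choose a shift of $W$ that reproduces the drift at the single time $r$. Define the progressive process
\[
v_u^k:=\one_{\{u<r\}}L_k(r,u)\int_0^u\Sigma_k(w,r)^{-1}e^{-a_k(r-w)}\phi^k_w\,dw.
\]
By Minkowski's inequality in the variable $w$ and Lemma~\ref{lem:variance},
\[
\Big(\int_0^1|v_u|^2du\Big)^{1/2}\le\int_0^r|\Sigma(w,r)^{-1/2}S_{r-w}\phi_w|\,dw\le2c_0^{-1/2}M.
\]
By Fubini's theorem, $\int_0^rL_k(r,u)v^k_u\,du=\int_0^re^{-a_k(r-w)}\phi_w^k\,dw$. Hence $U_r=S_ry+\int_0^rL(r,u)\,d\widetilde W_u$, and \eqref{eq:girsanov} gives the claim.
\end{proof}

\begin{remark}\label{rem:singular}
There is no such estimate on path space. Let $A=0$ and $b\equiv h$. For $\phi\equiv1$, formula \eqref{eq:inverse} gives $v_s=\frac{c_H}{2H}s^{1/2-H}$, so that $\int_0^1v_s^2\,ds$ is of order $1/H$. By the Cameron--Martin theorem, the laws of $X$ and $x+\Bb$ are mutually singular if $\sum_k\langle h,e_k\rangle^2\lambda_k^{-2}H_k^{-1}=\infty$. When $\inf_kH_k=0$, this happens for some $h$ with $\|h\|_Q<\infty$.
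\end{remark}

\section{Strong solutions and Malliavin derivative}\label{sec:strong}

The construction has four steps.
\begin{enumerate}[\quad1)]
\item We approximate $f$ by smooth finite-dimensional drifts.
\item We bound the linearized equation along an arbitrary $M$-perturbation.
\item We deduce a stability estimate that does not depend on the smoothness of the drift.
\item We pass to the limit, and obtain existence, uniqueness and Malliavin differentiability.
\end{enumerate}

\subsection{Approximating sequence}
We call $f$ \emph{regular} if, for some $d$, it depends only on $(t,\pi_dz)$, takes values in $\R^d$, and is a bounded continuous function with bounded continuous spatial derivatives of all orders.

\begin{lemma}\label{lem:approx}
Let $\mu$ be a Borel probability measure on $[0,1]\times\R^\N$, and let $f$ be Borel with $|f|\le M$. There are regular $f^n$ with $|f^n|\le M$ such that $f^n\to f$ in $L^p(\mu;\ell^2)$ for all $p<\infty$.
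\end{lemma}
\begin{proof}
By boundedness it suffices to consider $p=2$. The conditional expectations of $\pi_df$ given $(t,\pi_dz)$ converge to $f$ as $d\to\infty$. Each of them is an $L^2$-limit of compactly supported continuous functions on $[0,1]\times\R^d$. Project the values of these functions onto the ball of radius $M$ and mollify in space.
\end{proof}

\subsection{The linearized equation}\label{sec:linear}
Let $f$ be regular with $|f|\le M$, and let $U$ be an $M$-perturbation with drift $\phi$. No relation between $\phi$ and $f$ is assumed. In this subsection we keep only the first $d$ coordinates of all objects, and we put $G_r:=\nabla f_r(U_r)$.

A deterministic measurable family $\sigma=(\sigma_r)_{r\in[s,1]}$ of bounded operators from a separable Hilbert space into $\R^d$ is called \emph{$s$-admissible} if $\sigma_r\sigma_r^*\le\Theta(r-s)^2$. In that case
\begin{equation}\label{eq:adm}
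\|F\sigma_r\|\le\|F\,\Theta(r-s)\|\qquad\text{for every $d\times d$ matrix }F,
\end{equation}
and $\sigma$ is also $u$-admissible for $u\ge s$. Let $\Xi^\sigma$ solve the linear equation
\begin{equation}\label{eq:Xi}
\Xi^\sigma_{s,t}=\int_s^tS_{t-r}G_r(\sigma_r+\Xi_{s,r}^\sigma)\,dr.
\end{equation}
The first two terms of its Picard expansion are
\[
I^\sigma_{s,t}:=\int_s^tS_{t-r}G_r\sigma_r\,dr,\qquad \II^\sigma_{s,t}:=\int_s^t\int_s^{r'}S_{t-r'}G_{r'}S_{r'-r}G_r\sigma_r\,dr\,dr'.
\]
We omit the superscript for the $s$-admissible family $\sigma_r=S_{r-s}$. Thus $J_{s,t}:=S_{t-s}+\Xi_{s,t}$ is the fundamental matrix of the linearized equation. Uniqueness for \eqref{eq:Xi} gives
\begin{equation}\label{eq:chen}
\Xi^\sigma_{s,t}=\Xi^\sigma_{u,t}+(S_{t-u}+\Xi_{u,t})\,\Xi^\sigma_{s,u},\qquad s\le u\le t.
\end{equation}

\begin{proposition}\label{prop:linear}
For all $p\ge2$, $0\le s<t\le1$ and $s$-admissible $\sigma$,
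\[
\|\Xi^\sigma_{s,t}\|_{p|s}\le C\sqrt{t-s}.
\]
\end{proposition}
\begin{proof}
\emph{Step 1: reduction to a rough drift.} For each $k$ with $H_k\ge\frac14$, let $v^k$ be associated with $\phi^k$ as in \eqref{eq:inverse}. Let $v^k=0$ for the other $k$. By \eqref{eq:cost}, $\int_0^1|v_s|^2ds\le C$. Under $\widetilde\Pb$, the process $U$ is an $M$-perturbation with respect to $\widetilde W$, and its drift is rough. The quantity $\Xi^\sigma$ is defined pathwise in terms of $U$. By \eqref{eq:girsanov}, the assertion for $2p$ under $\widetilde\Pb$ implies the assertion for $p$ under $\Pb$.

So we may assume that $\phi$ is rough. Proposition~\ref{prop:iterated} then gives $\E_s\|I^\sigma_{s,t}\|^2+\|\E_s\II^\sigma_{s,t}\|\le C(t-s)$. We apply Lemma~\ref{lem:JN} to $V_u=\int_s^uS_{t-r}G_r\sigma_r\,dr$, for which $V_t-V_u=I^\sigma_{u,t}$, and obtain
\begin{equation}\label{eq:input}
\|I^\sigma_{s,t}\|_{p|s}\le C\sqrt{t-s},\qquad\|\E_s\II^\sigma_{s,t}\|\le C(t-s).
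\end{equation}

\emph{Step 2: dyadic expansion.} Put $R^\sigma:=\Xi^\sigma-I^\sigma$. Since $G$ is bounded,
\[
\|R^\sigma_{s,t}\|+\|\II^\sigma_{s,t}\|\le C_f(t-s)^2
\]
uniformly in $\sigma$. Therefore
\[
\rho(\tau):=\sup\Big\{\frac{\|R^\sigma_{s,t}\|_{p|s}}{t-s}:\ 0<t-s\le\tau,\ \sigma\text{ is $s$-admissible}\Big\}
\]
is finite and tends to $0$ as $\tau\to0$.

For a two-parameter process $F$ and an interval $[u,w]$ with midpoint $v$, write $\Delta F_{u,w}:=F_{u,w}-S_{w-v}F_{u,v}-F_{v,w}$. Let $\mathcal D_n$ be the partition of $[s,t]$ into $2^n$ equal intervals. If $\|F_{u,w}\|\le C_f(w-u)^2$, telescoping gives
\begin{equation}\label{eq:dyadic}
F_{s,t}=\sum_{n\ge0}\ \sum_{[u,w]\in\mathcal D_n}S_{t-w}\,\Delta F_{u,w}.
\end{equation}
We have $\Delta I^\sigma=0$ and $\Delta\II^\sigma_{u,w}=I_{v,w}I^\sigma_{u,v}$. Together with \eqref{eq:chen}, this yields
\begin{equation}\label{eq:deltas}
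\Delta R^\sigma_{u,w}=\Xi_{v,w}\Xi^\sigma_{u,v},\qquad\Delta(R^\sigma-\II^\sigma)_{u,w}=R_{v,w}\Xi^\sigma_{u,v}+I_{v,w}R^\sigma_{u,v}.
\end{equation}
Such products are estimated by $\|F'F\|_{p|u}\le\|F'\|_{p|v}\|F\|_{p|u}$, which holds for $\Fc_v$-measurable $F$.

\emph{Step 3: from one scale to the next.} We claim that there is $C_*=C_*(M,p)\ge1$ such that, for $\tau\le1$,
\begin{equation}\label{eq:bootstrap}
\rho(\tau/2)\sqrt\tau\le1\quad\Longrightarrow\quad\rho(\tau)\le C_*.
\end{equation}
Assume the inequality on the left. By \eqref{eq:input}, $\|\Xi^\sigma_{u,v}\|_{p|u}\le C\sqrt{v-u}$ whenever $v-u\le\tau/2$. For $w-u\le\tau$ we thus get from \eqref{eq:deltas}
\[
\|\Delta R^\sigma_{u,w}\|_{p|u}\le C(w-u),\qquad\|\Delta(R^\sigma-\II^\sigma)_{u,w}\|_{p|u}\le C\rho(\tau/2)(w-u)^{3/2}.
\]
Let $t-s\le\tau$. The second bound and \eqref{eq:dyadic} give
\[
\|R^\sigma_{s,t}-\II^\sigma_{s,t}\|_{p|s}\le C\rho(\tau/2)(t-s)^{3/2}\le C(t-s).
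\]
Hence, by \eqref{eq:input},
\begin{equation}\label{eq:mean}
\|\E_sR^\sigma_{s,t}\|\le C(t-s)\qquad\text{whenever }t-s\le\tau.
\end{equation}
Now let $\bar R_{u,w}:=R^\sigma_{u,w}-\E_uR^\sigma_{u,w}$. The variable
\[
\Delta\bar R_{u,w}=\Delta R^\sigma_{u,w}-\E_uR^\sigma_{u,w}+S_{w-v}\E_uR^\sigma_{u,v}+\E_vR^\sigma_{v,w}
\]
is $\Fc_w$-measurable and satisfies $\E_u\Delta\bar R_{u,w}=0$. By \eqref{eq:mean}, $\|\Delta\bar R_{u,w}\|_{p|u}\le C(w-u)$. In the expansion \eqref{eq:dyadic} of $\bar R_{s,t}$, the $n$-th inner sum is therefore a sum of martingale differences. By \eqref{eq:burkholder} its norm is at most $C2^{-n/2}(t-s)$. Summing over $n$ and adding \eqref{eq:mean} proves \eqref{eq:bootstrap}.

\emph{Step 4: conclusion.} Let $\tau_0=C_*^{-2}$. For large $n$ we have $\rho(2^{-n}\tau_0)\le C_*$. Descending induction on $n$ by means of \eqref{eq:bootstrap} gives $\rho(\tau_0)\le C_*$. With \eqref{eq:input}, this proves the proposition for $t-s\le\tau_0$. The general case follows from at most $\lceil1/\tau_0\rceil$ applications of \eqref{eq:chen}.
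\end{proof}

\subsection{Stability and Malliavin derivative for regular drifts}
Let $f$ be regular with $|f|\le M$. For $y\in\R^\N$ and a progressive $\ell^2$-valued process $g$ with $|g|\le2M$, the equation
\[
Y_t=S_ty+\int_0^tS_{t-s}\big(f(s,Y_s)+g_s\big)\,ds+Z_t
\]
has a unique solution $Y^{y,g}$, obtained pathwise by Picard iteration.

\begin{lemma}\label{lem:regular}
Let $p\ge2$ and $y'-y\in\ell^2$. Then
\begin{equation}\label{eq:stabreg}
\|Y^{y',g}_t-Y^{y,0}_t\|_{L^p(\Omega;\ell^2)}\le C\Big(|y'-y|+\int_0^t\|g_s\|_{L^p(\Omega;\ell^2)}\,ds\Big).
\end{equation}
Moreover, $\psi_t:=Y_t^{y,0}-S_ty-Z_t$ belongs to $\Db^{1,p}(\ell^2)$, and its Malliavin derivative with respect to $W$ satisfies $\E\|D\psi_t\|^p\le Ct^{p/2}$.
\end{lemma}
\begin{proof}
The coordinates $k>d$ are explicit and satisfy \eqref{eq:stabreg} with constant $1$. For $\theta\in[0,1]$, the process $Y^\theta:=Y^{y+\theta(y'-y),\theta g}$ is a $3M$-perturbation. Let $J^\theta$ be the fundamental matrix along $Y^\theta$. Variation of constants gives
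\[
\partial_\theta\pi_dY^\theta_t=J^\theta_{0,t}\pi_d(y'-y)+\int_0^tJ^\theta_{s,t}\pi_dg_s\,ds.
\]
Since $g_s$ is $\Fc_s$-measurable, Proposition~\ref{prop:linear} gives $\|J^\theta_{s,t}\pi_dg_s\|_{L^p}\le C\|g_s\|_{L^p}$, and likewise for the first term. Integration in $\theta$ proves \eqref{eq:stabreg}.

The variable $\psi_t$ is a continuously differentiable function, with bounded derivative, of the path $\pi_dZ\in C([0,1];\R^d)$. Hence $\psi_t\in\Db^{1,p}$. By the chain rule, $D\psi$ solves \eqref{eq:Xi} along $Y^{y,0}$ with $s=0$ and
\[
\sigma_rh=\int_0^rL(r,u)h_u\,du,\qquad h\in L^2([0,1];\R^d).
\]
This family is $0$-admissible, because $\sigma_r\sigma_r^*=\Sigma(0,r)\le\omega(1)\le\Theta(r)^2$. So Proposition~\ref{prop:linear} applies.
\end{proof}

\subsection{Strong solution}
We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $H_k\in(0,\frac12]$, $a_k\ge0$ and $\lambda_k>0$ satisfy \eqref{eq:standing}. Let $b:[0,1]\times\Hc\to\Hc$ be Borel with $\sup_{t,z}\|b(t,z)\|_Q\le M$. Then the following holds for every $x\in\Hc$ and $p\ge2$, with a constant $C$ that depends only on $M$ and $p$.
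\begin{enumerate}[(i)]
\item Equation \eqref{eq:SDE} has a strong solution $X$ on every stochastic basis. Pathwise uniqueness and uniqueness in law hold.
\item For every $t$ we have $X_t\in\Db^{1,p}(\Hc)$, and
\[
\E\big\|D\big[Q^{-1/2}(X_t-e^{tA}x-\Zb_t)\big]\big\|^p\le Ct^{p/2}.
\]
\item If $X'$ is the solution with data $(x',b')$ and $\sup_{t,z}\|b'(t,z)\|_Q\le M$, then
\[
\big(\E\|X_t-X'_t\|_Q^p\big)^{1/p}\le C\Big(\|x-x'\|_Q+\int_0^t\big(\E\|(b-b')(s,X'_s)\|_Q^p\big)^{1/p}ds\Big).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
We work with \eqref{eq:Y}. Let $\mu_y(dt,dz):=dt\,\Pb(S_ty+Z_t\in dz)$, and let $f^n$ be given by Lemma~\ref{lem:approx} for $\mu_y$. Denote by $Y^n$ the solution of \eqref{eq:Y} with drift $f^n$. It is a non-anticipating function of the noise. By Proposition~\ref{prop:occupation} and H\"older's inequality, every $M$-perturbation $U$ starting at $y$ satisfies
\begin{equation}\label{eq:occ}
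\int_0^1\|F(s,U_s)\|_{L^p(\Omega;\ell^2)}\,ds\le C\|F\|_{L^{2p}(\mu_y;\ell^2)}
\end{equation}
for Borel functions $F$.

\emph{Existence.} The process $Y^m$ solves the equation with drift $f^n$ and forcing $g_s=(f^m-f^n)(s,Y^m_s)$. By \eqref{eq:stabreg} and \eqref{eq:occ},
\[
\sup_t\|Y^m_t-Y^n_t\|_{L^p}\le C\|f^m-f^n\|_{L^{2p}(\mu_y)}\longrightarrow0\qquad(m,n\to\infty).
\]
Put $\phi^n_s:=f^n(s,Y^n_s)$. For fixed $j$,
\[
|\phi_s^n-\phi_s^m|\le|f^n-f^j|(s,Y^n_s)+C_{f^j}|Y^n_s-Y^m_s|+|f^j-f^m|(s,Y^m_s).
\]
Let $m,n\to\infty$ and then $j\to\infty$. By \eqref{eq:occ}, $\phi^n$ converges in $L^1([0,1]\times\Omega;\ell^2)$ to some $\phi$. The limit can be chosen progressive for the filtration of the noise and with $|\phi|\le M$.

Let $Y$ be the $M$-perturbation starting at $y$ with drift $\phi$. Then $Y_t^n-Y_t\to0$ in every $L^p(\Omega;\ell^2)$. The last display remains true with $(\phi^m_s,f^m,Y^m)$ replaced by $(f(s,Y_s),f,Y)$, and \eqref{eq:occ} applies to $Y$. Therefore $\phi_s=f(s,Y_s)$ almost everywhere, and $Y$ is a strong solution.

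\emph{Uniqueness and stability.} Let $U$ be any $M$-perturbation on the given basis, with drift $\phi'$ and starting point $y'$ such that $y'-y\in\ell^2$. Let $\vartheta$ be a stopping time. On $[0,\vartheta]$, the process $U$ agrees with the solution for the drift $f^n$, the starting point $y'$ and the forcing $g_s=\one_{\{s<\vartheta\}}(\phi'_s-f^n(s,U_s))$. We apply \eqref{eq:stabreg} and let $n\to\infty$. By Lemma~\ref{lem:variance} and the Cameron--Martin theorem, $\mu_{y'}\ll\mu_y$. Hence $f^n\to f$ in $L^{2p}(\mu_{y'})$ as well, and \eqref{eq:occ} for $y'$ yields
\begin{equation}\label{eq:star}
\|\one_{\{t\le\vartheta\}}(U_t-Y_t)\|_{L^p}\le C\Big(|y'-y|+\int_0^t\big\|\one_{\{s<\vartheta\}}\big(\phi'_s-f(s,U_s)\big)\big\|_{L^p}\,ds\Big).
\end{equation}
With $\vartheta=1$ this gives pathwise uniqueness and (iii). In particular, every weak solution is the limit of the processes $Y^n$, whose laws do not depend on the basis. Uniqueness in law follows.

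\emph{Malliavin differentiability.} By Lemma~\ref{lem:regular}, the variables $Y_t^n-S_ty-Z_t$ are bounded in the reflexive space $\Db^{1,p}(\ell^2)$. They converge in $L^p$ to $Y_t-S_ty-Z_t$. So the limit lies in $\Db^{1,p}(\ell^2)$ and satisfies the same bound. Since $\lambda$ is bounded and $\Zb_t$ belongs to the first Wiener chaos, (ii) follows.
\end{proof}

\begin{corollary}\label{cor:local}
Suppose that $\Zb$ has continuous paths in $\Hc$ and that $b$ is Borel. If $\|b\|_Q$ is bounded on bounded subsets of $[0,1]\times\Hc$, then continuous solutions of \eqref{eq:SDE} are pathwise unique. If $\|b(t,z)\|_Q\le M(1+\|z\|_\Hc)$, then a continuous strong solution exists.
\end{corollary}
\begin{proof}
Let $X^N$ be the solution for the drift $b\one_{\{\|z\|_\Hc<N\}}$, $N\in\N$. Let $X$ be a continuous solution for $b$, and let $\vartheta$ be its exit time from the open ball of radius $N$. Apply \eqref{eq:star} to the truncated drift and to the perturbation with $\phi'_s=\one_{\{s<\vartheta\}}\iota b(s,X_s)$. This gives $X=X^N$ on $[0,\vartheta]$, and uniqueness follows.

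In the same way, for $N'>N$ we have $X^{N'}=X^N$ until $X^{N'}$ leaves that ball. Under linear growth, Gr\"onwall's lemma bounds $\sup_t\|X_t^N\|_\Hc$ by a finite random variable independent of $N$. So $X^N$ is almost surely eventually constant in $N$, and its limit is a strong solution.
\end{proof}

\section{Examples and optimality}\label{sec:examples}

The drifts of \cite{BBMP} satisfy $\|b\|_Q\le\sum_k\|b_k\|_\infty/\lambda_k<\infty$, so their theorem is contained in Theorem~\ref{thm:main}. Condition \eqref{eq:cond} does not require any decay of $\|b_k\|_\infty/\lambda_k$. For example, it holds for $b(t,z)=\lambda_{n(t,z)}e_{n(t,z)}$, where $n:[0,1]\times\Hc\to\N$ is an arbitrary Borel function.

The choice $H_k=\frac12$, $\lambda_k=1$ gives the following result.

\begin{corollary}\label{cor:DFPR}
Let $A$ be self-adjoint and negative definite with $A^{-1}$ of trace class, and let $b:\Hc\to\Hc$ be bounded and Borel. Then \eqref{eq:DFPR} has a pathwise unique strong mild solution for every $x\in\Hc$. The solution is Malliavin differentiable, and $x\mapsto X_t$ is Lipschitz from $\Hc$ to $L^p(\Omega;\Hc)$ for every $p\ge2$.
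\end{corollary}

This covers the stochastic heat equation on $(0,\pi)$ with Dirichlet boundary conditions, space-time white noise and an arbitrary bounded Borel drift on $L^2(0,\pi)$.

We now show that \eqref{eq:cond} is the right condition for equation \eqref{eq:A0}.

\begin{theorem}\label{thm:sharp}
Let $A=0$, $H_k\in(0,\frac12]$, $\lambda_k>0$, $\lambda\in\ell^2$ and $x\in\Hc$. Let $\Kc\subset\Hc$ be bounded, closed and convex with $0\in\Kc$. The following statements are equivalent.
\begin{enumerate}[(i)]
\item $\Kc\subset Q^{1/2}\Hc$.
\item For every Borel $b:[0,1]\times\Hc\to\Kc$, equation \eqref{eq:A0} has a strong solution which is pathwise unique and unique in law.
\item For every such $b$ there is a weak solution.
\item For every such $b$ uniqueness in law holds.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (i). The sets $\Kc\cap\{\|\cdot\|_Q\le n\}$ are closed and cover $\Kc$. By Baire's theorem one of them contains a relative neighbourhood of a point $z_0\in\Kc$. As $\Kc$ is bounded and convex, there is $\theta>0$ such that this neighbourhood contains $z_0+\theta(\Kc-z_0)$. Hence $\|\cdot\|_Q$ is bounded on $\Kc$, and Theorem~\ref{thm:main} gives (ii). Clearly (ii) implies (iii) and (iv).

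Suppose now that (i) fails, and pick $h\in\Kc$ with $\|h\|_Q=\infty$. Choose $n_j$ such that $s_j:=\sum_{k\le n_j}\lambda_k^{-2}\langle h,e_k\rangle^2\ge2^j$, and put
\[
l_j(z):=\frac1{s_j}\sum_{k\le n_j}\frac{\langle h,e_k\rangle\langle z,e_k\rangle}{\lambda_k^2},\qquad E:=\Big\{z\in\Hc:\limsup_{j\to\infty}l_j(z-x)>0\Big\}.
\]
Then $l_j(h)=1$ and $\E\,l_j(\Bb_t)^2\le2^{-j}$. Thus, for each $t$, almost surely $l_j(\Bb_t)\to0$. On this event, for all $c\ge0$,
\begin{equation}\label{eq:detect}
x+ch+\Bb_t\in E\quad\Longleftrightarrow\quad c>0.
\end{equation}
For $b=h\one_E$, it follows from \eqref{eq:detect} and Fubini's theorem that both $x+\Bb_t$ and $x+th+\Bb_t$ are strong solutions. Their laws differ, so (iv) fails.

For $b=h\one_{E^c}$, any weak solution has the form $x+\chi_th+\Bb_t$, where $\chi$ is Lipschitz and nondecreasing with $\chi_0=0$. By \eqref{eq:detect}, almost surely $\dot\chi_t=\one_{\{\chi_t=0\}}$ for almost every $t$. But $\dot\chi=0$ almost everywhere on $\{\chi=0\}$. Hence $\dot\chi=0$ almost everywhere, so $\chi\equiv0$ and $\dot\chi=1$, a contradiction. Thus (iii) fails.
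\end{proof}

In particular, let $C_k\ge0$ with $\sum_kC_k^2\lambda_k^2<\infty$. Then \eqref{eq:A0} is well-posed for all Borel drifts with $|b_k|\le C_k\lambda_k$ if and only if $\{C_k\}_k\in\ell^2$.

\appendix

\section{Estimate of the iterated integrals}

We use the notation of Section~\ref{sec:linear}. Throughout this appendix, $f$ is regular with $|f|\le M$, and $U$ is an $M$-perturbation in $\R^d$ whose drift $\phi$ is \emph{rough}.

\begin{proposition}\label{prop:iterated}
For $0\le s<t\le1$ and $s$-admissible $\sigma$, almost surely
\[
\E_s\|I^\sigma_{s,t}\|^2+\|\E_s\II^\sigma_{s,t}\|\le C(t-s).
\]
\end{proposition}

Fix $s$ and an event $E\in\Fc_s$ of positive probability, and write $\E':=\E[\,\cdot\,|E]$. It suffices to bound $\E'\|I^\sigma_{s,t}\|^2$ and $\|\E'\II^\sigma_{s,t}\|$ uniformly in $E$. Note that $\E'\E_u=\E'$ for $u\ge s$.

For $u\le r$ we switch off the drift at time $u$ and set
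\[
U^u_r:=S_ry+\int_0^uS_{r-w}\phi_w\,dw+Z_r=m_{u,r}+\xi_{u,r},\qquad\xi_{u,r}:=\int_u^rL(r,w)\,dW_w.
\]
Here $m_{u,r}$ is $\Fc_u$-measurable, while $\xi_{u,r}$ is independent of $\Fc_u$ and has covariance $\Sigma(u,r)$. The map $u\mapsto U_r^u$ is Lipschitz with derivative $S_{r-u}\phi_u$, and $U^r_r=U_r$.

Let $c_1:=c_0^2/4$. By Lemmas~\ref{lem:smooth} and~\ref{lem:variance}, for diagonal $\Lambda\ge c_1\omega(\tau)$, $\tau'\ge\tau$ and $h=S_{\tau'}\phi_u$,
\begin{equation}\label{eq:grad}
\|(\nabla P_\Lambda f_r)\Theta(\tau)\|\le C\tau^{-1/2},\qquad\|(\nabla\partial_hP_\Lambda f_r)\Theta(\tau)\|\le C\tau^{-3/4}.
\end{equation}
The second bound is where the roughness of $\phi$ is used. Next we define
\[
q(\delta):=\frac{c_1}2\int_0^\delta\Theta(\theta)^2d\theta.
\]
By Lemma~\ref{lem:variance}, $q(\delta)\le c_1\omega(\delta)\le\frac12\Sigma(u,r)$ if $\delta\le r-u$. For $\delta>0$ and $s\le u\le r-\delta$ let
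\[
\Ec_r(\delta,u):=\E'\Big[\Big(P_{\Sigma(u,r)-q(\delta)}\big\|(\nabla P_{q(\delta)}f_r)\Theta(\delta)\big\|^2\Big)(m_{u,r})\Big].
\]
The pointwise bound \eqref{eq:grad} is of order $\delta^{-1}$ for this quantity. The next lemma shows that it is nevertheless integrable.

\begin{lemma}\label{lem:square}
For $r\in(s,1]$ and $j\in\{1,2\}$,
\[
\int_0^{(r-s)/j}\Ec_r(\delta,r-j\delta)\,d\delta\le C.
\]
\end{lemma}
\begin{proof}
Define
\[
F(\delta,u):=\E'\big[\big(P_{\Sigma(u,r)-q(\delta)}|P_{q(\delta)}f_r|^2\big)(m_{u,r})\big]\in[0,M^2].
\]
The heat equation and the identity $\frac12\partial_k^2|g|^2-\langle g,\partial_k^2g\rangle=|\partial_kg|^2$ give
\begin{equation}\label{eq:Fdelta}
\partial_\delta F(\delta,u)=-\frac{c_1}2\,\Ec_r(\delta,u).
\end{equation}
For $s\le u_1<u_2\le r-\delta$ we have
\[
m_{u_2,r}=m_{u_1,r}+\int_{u_1}^{u_2}L(r,w)\,dW_w+\int_{u_1}^{u_2}S_{r-w}\phi_w\,dw.
\]
If the last integral is deleted in the definition of $F(\delta,u_2)$, conditioning on $\Fc_{u_1}$ gives exactly $F(\delta,u_1)$. We bound the effect of this deletion by applying Lemma~\ref{lem:smooth} to $|P_{q(\delta)}f_r|^2$, with $\Lambda=\Sigma(u_2,r)-q(\delta)\ge\frac{c_0}2\omega(r-u_2)$. By \eqref{eq:shift},
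\begin{equation}\label{eq:Fu}
|F(\delta,u_2)-F(\delta,u_1)|\le C(u_2-u_1)(r-u_2)^{-1/2}.
\end{equation}
Combining \eqref{eq:Fdelta} and \eqref{eq:Fu}, we get for $0<\delta<\delta'\le(r-s)/j$
\[
\frac{c_1}2\int_\delta^{\delta'}\Ec_r(\theta,r-j\delta')\,d\theta\le F(\delta,r-j\delta)-F(\delta',r-j\delta')+C(\delta'-\delta)\delta^{-1/2}.
\]
Sum this over a partition of $[\varepsilon,(r-s)/j]$. The terms involving $F$ telescope. Since $\Ec_r$ is continuous, we may let the mesh and then $\varepsilon$ tend to zero.
\end{proof}

\begin{lemma}\label{lem:twopoint}
Let $\beta_{r,r'}$, $s<r<r'<t$, be a deterministic measurable family of bilinear maps from pairs of $d\times d$ matrices into a separable Hilbert space, such that
\begin{equation}\label{eq:beta}
\|\beta_{r,r'}(F',F)\|\le\|F'\Theta(r'-r)\|\,\|F\,\Theta(r-s)\|.
\end{equation}
Then
\[
\iint_{s<r<r'<t}\big\|\E'\beta_{r,r'}\big(\nabla f_{r'}(U^r_{r'}),G_r\big)\big\|\,dr\,dr'\le C(t-s).
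\]
\end{lemma}
\begin{proof}
Fix $r<r'$, and put $\delta:=r'-r$ and $v:=s\vee(r-\delta)$. For $u\in[v,r]$ let
\[
\Phi(u):=\beta_{r,r'}\big(\nabla f_{r'}(U^u_{r'}),\nabla f_r(U^u_r)\big).
\]
We have to estimate $\E'\Phi(r)=\E'\Phi(v)+\int_v^r\E'\Phi'(u)\,du$.

\emph{Covariance.} Let $u\in[v,r)$, and let $\varrho_k$ be the correlation of $\xi^k_{u,r}$ and $\xi^k_{u,r'}$. Since $\xi_{u,r}$ is $\Fc_r$-measurable,
\[
(1-\varrho_k^2)\Sigma_k(u,r')\ge\Sigma_k(r,r')\ge c_0\omega_k(\delta).
\]
On the other hand, $\Sigma_k(u,r')\le\omega_k(r'-u)\le2\omega_k(\delta)$. Hence $1-|\varrho_k|\ge c_0/4$. As different coordinates are independent, it follows from \eqref{eq:var} that
\begin{equation}\label{eq:cov}
\operatorname{Cov}(\xi_{u,r},\xi_{u,r'})\ge c_1\omega(r-u)\oplus c_1\omega(\delta),
\end{equation}
where the left-hand side is the covariance matrix of the pair.

\emph{The drift term.} With $h=S_{r-u}\phi_u$ and $h'=S_{r'-u}\phi_u$,
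\[
\Phi'(u)=\beta_{r,r'}\big(\nabla\partial_{h'}f_{r'}(U^u_{r'}),\nabla f_r(U^u_r)\big)+\beta_{r,r'}\big(\nabla f_{r'}(U^u_{r'}),\nabla\partial_hf_r(U^u_r)\big).
\]
We condition on $\Fc_u$ and apply \eqref{eq:decouple} with the two matrices in \eqref{eq:cov}. By \eqref{eq:beta}, \eqref{eq:grad} and $\Theta(r-s)\le\Theta(r-u)$,
\[
\|\E_u\Phi'(u)\|\le C\delta^{-3/4}(r-u)^{-1/2}+C\delta^{-1/2}(r-u)^{-3/4}.
\]
Thus $\int_v^r\|\E'\Phi'(u)\|\,du\le C\delta^{-1/4}$. The integral of this bound over $(r,r')$ is at most $C(t-s)$.

\emph{The main term for $r-s\le\delta$.} Here $v=s$, and the same argument gives $\|\E'\Phi(s)\|\le C\delta^{-1/2}(r-s)^{-1/2}$. Again the integral is at most $C(t-s)$.

\emph{The main term for $r-s>\delta$.} Here $v=r-\delta=r'-2\delta$. By \eqref{eq:cov} we may apply \eqref{eq:decouple}, conditionally on $\Fc_v$, with $\Lambda=\Lambda'=q(\delta)$. The vectors $\eta$ and $\eta'$ then have covariances $\Sigma(v,r)-q(\delta)$ and $\Sigma(v,r')-q(\delta)$. From \eqref{eq:beta} and $\Theta(r-s)\le\Theta(\delta)$ we obtain
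\[
\|\E'\Phi(v)\|\le\tfrac12\,\Ec_r(\delta,r-\delta)+\tfrac12\,\Ec_{r'}(\delta,r'-2\delta).
\]
Integrate the first term in $\delta$ for fixed $r$, and the second in $\delta$ for fixed $r'$. By Lemma~\ref{lem:square} the total is at most $C(t-s)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:iterated}]
By \eqref{eq:adm}, the two bilinear maps
\[
\beta^1_{r,r'}(F',F)=\langle S_{t-r'}F'\sigma_{r'},S_{t-r}F\sigma_r\rangle,\qquad\beta^2_{r,r'}(F',F)=S_{t-r'}F'S_{r'-r}F\sigma_r
\]
satisfy \eqref{eq:beta}. Integrating over $s<r<r'<t$, we have
\[
\|I^\sigma_{s,t}\|^2=2\iint\beta^1_{r,r'}(G_{r'},G_r)\,dr\,dr',\qquad\II^\sigma_{s,t}=\iint\beta^2_{r,r'}(G_{r'},G_r)\,dr\,dr'.
\]
In both formulas we substitute
\[
G_{r'}=\nabla f_{r'}(U^r_{r'})+\int_r^{r'}\nabla\partial_hf_{r'}(U^u_{r'})\,du,\qquad h=S_{r'-u}\phi_u.
\]
The contribution of the first summand is bounded by Lemma~\ref{lem:twopoint}. In the second we condition on $\Fc_u$, with respect to which $G_r$ is measurable. This replaces the integrand by
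\[
V_{u,r'}:=\nabla\partial_hP_{\Sigma(u,r')}f_{r'}(m_{u,r'}),\qquad\text{where}\quad\|V_{u,r'}\Theta(r'-u)\|\le C(r'-u)^{-3/4}
\]
by \eqref{eq:grad}. Since $V_{u,r'}$ does not depend on $r$, we can carry out the integration over $r\in(s,u)$. The two contributions become
\begin{gather*}
2\,\E'\iint_{s<u<r'<t}\langle S_{t-r'}V_{u,r'}\sigma_{r'},S_{t-u}I^\sigma_{s,u}\rangle\,du\,dr',\\
\E'\iint_{s<u<r'<t}S_{t-r'}V_{u,r'}S_{r'-u}I^\sigma_{s,u}\,du\,dr'.
\end{gather*}
Both $\|V_{u,r'}\sigma_{r'}\|$ and $\|V_{u,r'}S_{r'-u}\|$ are at most $\|V_{u,r'}\Theta(r'-u)\|$. Consequently,
\begin{align*}
\E'\|I^\sigma_{s,t}\|^2+\|\E'\II^\sigma_{s,t}\|&\le C(t-s)+C\int_s^t\E'\|I^\sigma_{s,u}\|\,du\\
&\le C(t-s)+C\int_s^t\E'\|I^\sigma_{s,u}\|^2\,du.
\end{align*}
The integrand is bounded because $f$ is regular, so Gr\"onwall's lemma completes the proof.
\end{proof}

\section{Technical results}

Let $p\ge2$, and let $d_1,\dots,d_N$ be martingale differences with values in a Hilbert space, for a filtration starting from $\Fc_s$. Burkholder's inequality \cite{Burkholder}, applied conditionally on events in $\Fc_s$, and Minkowski's inequality give
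\begin{equation}\label{eq:burkholder}
\Big\|\sum_id_i\Big\|_{p|s}\le(p-1)\Big\|\Big(\sum_i\|d_i\|^2\Big)^{1/2}\Big\|_{p|s}\le(p-1)\Big(\sum_i\|d_i\|_{p|s}^2\Big)^{1/2}.
\end{equation}
The last lemma is a standard form of the John--Nirenberg inequality, compare \cite{LeJN}. We include the short proof.

\begin{lemma}\label{lem:JN}
Let $(V_u)_{u\in[s,t]}$ be an adapted process with values in a separable Hilbert space. Assume that $V_s=0$ and that the paths are Lipschitz with a deterministic constant. If $\kappa>0$ and $\E_u\|V_t-V_u\|^2\le\kappa^2$ for all $u\in[s,t]$, then $\|V_t\|_{p|s}\le C\kappa$, where $C$ depends only on $p$.
\end{lemma}
\begin{proof}
Choose $s=u_0<\dots<u_N=t$ such that $\|V_{u_i}-V_{u_{i-1}}\|\le\kappa$, and let $d_i:=\E_{u_i}V_t-\E_{u_{i-1}}V_t$. Since $\|\E_uV_t-V_u\|\le\kappa$, we have $\|d_i\|\le3\kappa$. By orthogonality, $\E_{u_i}\sum_{j>i}\|d_j\|^2\le\kappa^2$. Hence $\E_{u_i}\sum_{j\ge i}\|d_j\|^2\le10\kappa^2$, and successive conditioning gives
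\[
\E_s\Big(\sum_j\|d_j\|^2\Big)^n\le n!\,\E_s\sum_{j_1\le\dots\le j_n}\|d_{j_1}\|^2\cdots\|d_{j_n}\|^2\le n!\,(10\kappa^2)^n.
\]
The claim follows from the first inequality in \eqref{eq:burkholder} and $\|\E_sV_t\|\le\kappa$.
\end{proof}

\end{document}
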